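# Poisson laws from hyperbolicity or exponential mixing alone, and the central limit theorem for exponentially mixing diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every ergodic hyperbolic SRB measure of a $C^{1+\alpha}$ diffeomorphism satisfies the Poisson law for visits to balls around almost every point, with no assumption on mixing. The same holds for every ergodic equilibrium state of positive entropy of a Hölder potential on a surface. For SRB measures that may have zero exponents, two-fold exponential mixing alone implies both the Poisson law and the functional central limit theorem. For random diffeomorphisms with arbitrary ergodic driving we obtain quenched compound Poisson laws with no spectral or multiple-mixing hypothesis.

## 1. Introduction

### 1.1. Previous results

Atnip, Froyland, González-Tokman and Vaienti [AFGV] proved a quenched compound Poisson law for visits to shrinking random targets under ergodic driving. They assume a uniform spectral decomposition of the perturbed transfer operator cocycles and the existence of certain cluster limits, and they verify these assumptions for interval maps. We ask which properties of the dynamics force such laws. To my knowledge, the best previous general results for smooth systems are the following.

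* **Inducing schemes.** The Poisson law at almost every point is known for classes of Young towers with exponential tails [CC] or polynomial tails [PS, HW]. These results carry further conditions on dimensions or on the measure of annuli. The annulus condition is left as an assumption in [PS]; see also [PUZ]. Rates are not needed for interval maps [BT] or for billiards with a uniformly hyperbolic first return map [BuSu]. Certain partially hyperbolic systems are treated in [Do], and random systems with polynomial rates in [AHV].
* **Mixing of all orders.** Exponential mixing of all orders implies the central limit theorem [BG] and the Poisson law [DFL]. Auer [Au] proved quenched versions under stretched exponential mixing of all orders.
* **Two-fold mixing.** Exponential mixing implies the Bernoulli property for smooth measures [DKR] and SRB measures [Ma]. Dolgopyat, Kanigowski and Rodriguez Hertz ask whether it implies exponential mixing of all orders, noting that the latter gives the central limit theorem and the Poisson law [DKR, §1.2].

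We obtain both of these consequences directly from two-fold mixing. For hyperbolic SRB measures we remove all assumptions on rates, towers, dimensions and annuli.

### 1.2. Setting

Let $M$ be a closed Riemannian manifold of dimension $d$. Let $(\Omega,m,\sigma)$ be an invertible ergodic system on a standard probability space. Let $f_\omega$ be a measurable family of $C^2$ diffeomorphisms with $\log^+\|f_\omega^{\pm1}\|_{C^2}\in L^1(m)$. In the *deterministic* case, where $\Omega$ is a point, we only require $f\in C^{1+\alpha}$.

Put $T(\omega,x)=(\sigma\omega,f_\omega x)$. Let $\mu$ be an ergodic $T$-invariant probability with marginal $m$ and sample measures $\mu_\omega$. We identify each fibre with $M$. When $\omega$ is fixed, expectations and norms refer to $\mu_\omega$.

We call $\mu$ *SRB* if it has a positive Lyapunov exponent and absolutely continuous conditional measures on unstable manifolds. We call it *hyperbolic* if no exponent is zero. We consider three alternative hypotheses.

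* **(M)** $\mu$ is SRB, and there are $c>0$ and a finite measurable function $C(\omega)$ such that, for all Lipschitz $\varphi,\psi$ and $k\ge0$,
$$|\mathrm{Cov}_{\mu_\omega}(\varphi,\psi\circ f_\omega^k)|\le C(\omega)e^{-ck}\|\varphi\|_{\rm Lip}\|\psi\|_{\rm Lip}.$$
* **(H)** $\mu$ is a hyperbolic SRB measure. If $\Omega$ is not a point, the two-point motion $(\omega,x,y)\mapsto(\sigma\omega,f_\omega x,f_\omega y)$ is ergodic for $\int\mu_\omega\otimes\mu_\omega\,dm$.
* **(E)** The system is deterministic, and $\mu$ is a hyperbolic equilibrium state of a Hölder potential, with positive entropy.

A smooth exponentially mixing measure of a diffeomorphism has a positive exponent [DKR, Proposition 1.3], so it satisfies (M).

### 1.3. Results

Given measurable targets $H_n\subset\Omega\times M$ with fibres $H_{\omega,n}$, and positive numbers $a_n\to0$, define the point process
$$\mathcal N_n=\sum_{j\ge0}(1_{H_n}\circ T^j)\,\delta_{ja_n}.$$
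We assume:

* **(T1)** $\mu_\omega(H_{\omega,n})\le a_nt^*(\omega)$ for some $t^*\in L^1(m)$.
* **(T2)** There are $w_n\in(0,1)$ with $a_n\log w_n\to0$ such that, for a.e. $\omega$,
$$\mu_\omega\{y\in H_{\omega,n}:d(y,M\setminus H_{\omega,n})<w_n\}=o(a_n).$$

The scaling of [AFGV] is $a_n=1/n$.

**Theorem A.** *Assume (M), (H) or (E), and (T1), (T2). For a.e. $\omega$, the sequence $\mathcal N_n$ is tight under $\mu_\omega$, and every limit point is a compound Poisson process, possibly inhomogeneous in time.*

**Theorem B.** *In the deterministic case, assume (M), or (H), or (E) with $d=2$. For $\mu$-a.e. $x$, the process*
$$\sum_{j\ge0}(1_{B(x,r)}\circ f^j)\,\delta_{j\mu(B(x,r))}$$
*converges in law under $\mu$, as $r\to0$, to the Poisson process of rate one.*

For the next theorem, suppose that all $f_\omega$ preserve a smooth probability volume $\mathrm{vol}$. Let $H_{\omega,n}$ be balls with measurable centres $x_\omega$ that satisfy (T1) and $\mathrm{vol}(H_{\omega,n})/a_n\to t(\omega)>0$. Let $D_\omega\subset T_{x_\omega}M$ be the centred ball of volume $t(\omega)$, for the Lebesgue measure induced by $\mathrm{vol}$. Set
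$$\nu(\omega,p)=\#\{k\ge1:\ f_\omega^{-k}x_\omega=x_{\sigma^{-k}\omega},\ Df_\omega^{-k}p\in D_{\sigma^{-k}\omega}\},$$
$$\alpha_j=\int\mathrm{Leb}\{p\in D_\omega:\nu(\omega,p)=j\}\,dm(\omega).$$

**Theorem C.** *Suppose that $\mu=m\times\mathrm{vol}$ satisfies (M) or (H). There is a set $G\subset\Omega\times M$ of full measure, independent of the targets, with the following property. If $(\omega,x_\omega)\in G$ almost surely, then for a.e. $\omega$ the processes $\mathcal N_n$ converge in law to the compound Poisson process in which clusters of size $j\ge1$ arrive at rate $\alpha_{j-1}-\alpha_j$.*

*If the system is deterministic, satisfies (M), and has a dominated splitting $E^{uu}\oplus F$ with $E^{uu}\neq0$ uniformly expanded, then one can take $G=M$. In particular, the limit is then Poisson at every nonperiodic point.*

For example, let the $f_\omega$ be independent, uniformly chosen among the toral automorphisms $\left(\begin{smallmatrix}1&\pm2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\\pm2&1\end{smallmatrix}\right)$. Furstenberg's theorem and Kakutani's random ergodic theorem give (H). For almost every fixed centre and nonrandom radii, $\nu$ counts the returns to the identity of simple random walk on the free group of rank two. With $t=1$ this gives $\alpha_j=\frac23\,3^{-j}$, so the limit is Pólya–Aeppli.

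**Theorem D.** *In the deterministic case, assume (M). Let $\varphi$ be Hölder with mean zero, and put $S_n=\sum_{j<n}\varphi\circ f^j$. The linearly interpolated processes $n^{-1/2}S_{nt}$ converge in law in $C[0,1]$ to Brownian motion with variance $\varsigma^2=\sum_{k\in\mathbb Z}\int\varphi\cdot\varphi\circ f^k\,d\mu\ge0$.*

Ergodicity and positive entropy do not suffice in Theorem B. Take a cat map times the rotation by an irrational $\vartheta$ with $\|q\vartheta\|<e^{-q}$ for infinitely many $q$, and put $r=q^{-2}$. During time $O(r^{-3})$ the circle coordinate stays within $o(r)$ of $q$ points, so the ball is hit with probability $O(qr)\to0$.

We do not obtain rates of convergence, and we do not decide whether exponential mixing implies exponential mixing of all orders. Our maps are invertible, so the interval maps of [AFGV] are not special cases.

All four theorems rest on one independence statement, Theorem 4.1. Its proof under (M) compares nearby unstable leaves for a finite time. This idea comes from the fake centre-stable holonomies of [DKR], although we construct no foliation. The passage from asymptotic independence to compound Poisson limits goes back to [HHL]. Our use of asymptotic invariance is in the spirit of [Zw], and the treatment of short returns in Theorem B follows [PS].

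## 2. Preliminaries

### 2.1. Facts from Pesin theory

We use the following standard facts, and the absolute continuity of stable holonomies. See [BP, LS, Le] for the deterministic case and [LQ, BL, KL] for the random case.

Let $\mu$ be SRB and $u=\dim E^u$. There are $\lambda>0$, $\beta\in(0,1]$, a measurable partition $\xi$ subordinate to the unstable manifolds, and an a.e. finite measurable function $\ell\ge1$ with the properties below. We write $\mu_z^\xi$ for the conditional measures and call the sets $\Lambda=\{\ell\le\mathrm{const}\}$ *blocks*.

* **(P1)** For $y,y'\in\xi(z)$ and $k\ge0$, $d(T^{-k}y,T^{-k}y')\le\ell(z)e^{-\lambda k}d(y,y')$.
* **(P2)** Within distance $1/\ell(z)$ of $z$, the atom $\xi(z)$ coincides with the local unstable manifold $W(z)$. In normal coordinates this is a graph over $E^u(z)$, tangent to it at $z$, with $C^{1+\beta}$ norm at most $\ell(z)$. On it, $\mu_z^\xi$ has a density $\rho$ with respect to leaf volume, and $\|\log\rho\|_{C^\beta}\le\ell(z)$.
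* **(P3)** On each block, $E^u$ is $\beta$-Hölder within fibres, with a constant depending only on the block.
* **(P4)** For each small $\tau>0$, we can enlarge $\ell$ so that the following holds with $\ell_j=\ell(z)e^{\tau j}$, $j\ge0$. There are charts $\Psi_j=\exp_{T^jz}\circ\,\Theta_j$, where $\Theta_j$ is linear, $\|\Theta_j^{\pm1}\|\le\ell_j$, and $\Theta_j(\mathbb R^u\times0)=E^u(T^jz)$. The maps $F_j=\Psi_{j+1}^{-1}T\Psi_j$ are defined on $B(0,1/\ell_j)$ and satisfy
$$DF_j(0)=\mathrm{diag}(A_j,B_j),\qquad\|A_j^{-1}\|\le e^{-\lambda},\qquad\|B_j\|\le e^\tau,$$
$$\|DF_j(p)-DF_j(0)\|\le\ell_j|p|^\beta.$$

The constants $\lambda$ and $\beta$ do not depend on $\tau$.

Under (E) we use symbolic dynamics instead [Sa1, Sa2, BO]. The measure $\mu$ is the image, under a Hölder factor map, of an ergodic equilibrium state of a bounded Hölder potential on a transitive countable Markov shift. By [BzS], as applied in [Sa2], this state is a $g$-measure for which $\log g$ has summable variations. Whenever partitions are used under (E), we work on this shift. Sets and functions on $M$ are pulled back, and diameters are measured after projection to $M$.

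**Lemma 2.1 (product structure).** *Under (H) or (E), there are measurable partitions $\xi,\eta$, each atom of which lies in one fibre, such that the following hold.*

1. *For some $\lambda>0$ and a.e. finite $\ell$, and all $k\ge0$,*
$$\operatorname{diam}T^{-k}\xi(z)+\operatorname{diam}T^k\eta(z)\le\ell(z)e^{-\lambda k}.$$
2. *Under $\mu_\omega$, the joint law of $(\xi(z),\eta(z))$ is absolutely continuous with respect to the product of its marginals.*

*Proof.* Under (E), take the partitions by nonpositive and by nonnegative coordinates. Under (H), take $\xi$ as above and let $\eta$ be subordinate to the stable manifolds. Statement 1 is immediate.

For statement 2, it suffices to find a single $\sigma$-finite measure that dominates almost all conditional laws of one variable given the other. Indeed, the joint law then has a density with respect to some product measure, and this density vanishes a.e. where either marginal density vanishes.

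Under (E), summable variations imply that futures with the same first two symbols give equivalent conditional laws of the past. There are only countably many such classes.

Under (H), fix $\omega$. Cover almost all of the fibre by countably many small subsets $R$ of Pesin blocks, chosen with two properties. First, the local stable manifolds of points of $R$ cross a fixed disc $\Sigma_R$, and all local unstable manifolds of points of $R$, transversally. Second, points of $R$ with the same stable projection $\pi_R$ to $\Sigma_R$ lie in the same atom of $\eta$. Then $m_R(Y)=\mathrm{Leb}\,\pi_R(R\cap Y)$ is a finite measure on the $\eta$-saturated sets $Y$. By the SRB property and the absolute continuity of stable holonomy, a weighted sum of the $m_R$ dominates almost every $\mu^\xi_z$ on these sets. ∎

We write the density in statement 2 as a function $\kappa(y,y')$ of two points in the same fibre. It depends only on $(\xi(y),\eta(y'))$, and its integral in either variable is $1$.

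### 2.2. Two averaging lemmas

**Lemma 2.2 (Maker).** *Suppose $0\le e_n\le e^*\in L^1(m)$ and $\limsup e_n\le e$ a.e. Then for a.e. $\omega$ and every bounded interval $J\subset[0,\infty)$,*
$$\limsup_n\ a_n\sum_{ja_n\in J}e_n(\sigma^j\omega)\le|J|\int e\,dm.$$

*Proof.* Apply Birkhoff's theorem to $\sup_{n\ge n_0}e_n$ and let $n_0\to\infty$. ∎

**Lemma 2.3.** *Suppose $0\le e_k\le1$ and $e_k\to0$ $\mu$-a.e. For $\mu$-a.e. $(\omega,x)$, the $\mu_\omega$-average of $e_k$ over $B(x,r)$ tends to $0$ as $k\to\infty$, uniformly in small $r$.*

*Proof.* The functions $\sup_{k\ge k_0}e_k$ decrease to $0$ in $L^1(\mu_\omega)$. By Besicovitch's weak $(1,1)$ inequality, their centred maximal functions decrease to $0$ a.e. For functions on the shift, first take conditional expectations onto $M$. ∎

## 3. Averaging along unstable leaves

For fixed $\omega$ and an interval $I$, put $d_I(y,z)=\max_{j\in I\cap\mathbb Z}d(T^jy,T^jz)$.

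A function of an orbit segment of length $g$ may have a Lipschitz constant as large as $e^{Cg}$. The next lemma shows that averaging along unstable leaves lowers the exponent $C$ as much as we wish, up to a small error in $L^1$. It uses no mixing.

**Lemma 3.1.** *Let $\mu$ be SRB, $0<\varepsilon\le\lambda/2$ and $0<\gamma<1$. There are $g_0$ and a set $\Omega'$ with $m(\Omega')>1-\gamma$ such that, for $\omega\in\Omega'$ and $g\ge g_0$, there is a finite partition $\mathcal Q$ of $M$ with the following property. If $V:M\to[0,1]$ is $e^{\varepsilon g/4}$-Lipschitz for $d_{[0,g]}$, then some $h:M\to[0,1]$ satisfies*
$$\operatorname{Lip}h\le e^{2\varepsilon g},\qquad\|E[V\mid\xi\vee\mathcal Q]-h\|_{L^1(\mu_\omega)}\le\gamma.$$

*Proof.* Put
$$s=e^{-\varepsilon g},\qquad w=s^{1+\beta/2},\qquad b=s^{1/4},\qquad\theta=\gamma/6.$$
We write $A\lesssim B$ if $A\le Ce^{C'\tau g}B$, where $C$ may depend on the block chosen below and $C'$ depends only on $d$. Fix $\tau<\lambda/4$ in (P4) so small that each of the finitely many such factors below is at most $s^{-\beta/100}$ for large $g$.

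Choose a block $\Lambda$ for which $\Omega'=\{\omega:\mu_\omega(\Lambda^c)\le\theta^2/2\}$ has measure greater than $1-\gamma$. Fix $\omega\in\Omega'$. All terms $o(1)$ below are as $g\to\infty$, uniformly in $\omega$, $V$ and the points involved.

**Step 1: the partition.** Take a maximal $s/4$-separated set. About each of its points take a ball whose radius is uniformly distributed in $[s/4,s/2]$. A given point is within $w$ of one of the boundary spheres with probability $O(w/s)$. We can therefore fix the radii so that the partition $\mathcal Q$ generated by the balls satisfies $B(z,w)\subset\mathcal Q(z)$ outside a set of $\mu_\omega$-measure $o(1)$. Its atoms have diameter at most $s$.

Write $P=E[\,\cdot\mid\xi\vee\mathcal Q]$, and set
$$\Lambda_1=\{z\in\Lambda:B(z,w)\subset\mathcal Q(z)\},\qquad\Lambda_2=\{y\in\Lambda_1:P1_{\Lambda_1}(y)\ge1-\theta\}.$$
For large $g$ we have $\mu_\omega(\Lambda_1^c)\le\theta^2$, and hence $\mu_\omega(\Lambda_2^c)\le2\theta$. We will show that, after discarding a null set,
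$$|PV(y)-PV(y')|\le4\theta\qquad\text{if }y,y'\in\Lambda_2,\ d(y,y')\le s^2.\tag{3.1}$$
This proves the lemma, because
$$h(z)=\min\Big\{1,\ \inf_{y\in\Lambda_2}\big(PV(y)+s^{-2}d(z,y)\big)\Big\}$$
is $s^{-2}$-Lipschitz and is within $4\theta$ of $PV$ on $\Lambda_2$.

Fix $y,y'$ as in (3.1). They lie in the same atom $Q$ of $\mathcal Q$. Put
$$W=W(y)\cap Q,\qquad W'=W(y')\cap Q,\qquad W_0=W\cap\Lambda_1,$$
and write $|\cdot|$ for leaf volume. By (P2), the conditional measures on $W$ and $W'$ equal normalized leaf volume up to a factor $1+o(1)$.

**Step 2: following both leaves for time $g$.** Fix $z\in W_0$, and use the charts along its orbit. Let $\mathcal B\subset\mathbb R^u\times\mathbb R^{d-u}$ be the product of the two centred balls of radius $b$.

By (P2) and (P3), within distance $R\ge s$ of $z$ the tangent planes of $W(y)$ and $W(y')$ make an angle $O(R^\beta)$ with $E^u(z)$. Since $z\in W(y)$ and $d(y,y')\le s^2$, both discs pass within $O(s^{1+\beta})$ of $z$. In the chart $\Psi_0$, each disc therefore meets $\mathcal B$ in the graph of a function $\phi_0$ over $\{|p|\le b\}$ which satisfies, for $j=0$,
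$$\operatorname{Lip}\phi_j\lesssim b^\beta,\qquad|\phi_j(0)|\lesssim s^{1+\beta}.\tag{3.2}$$

We check that the graph transform preserves (3.2) for $j\le g$. On $\mathcal B$, the nonlinear parts of all the $F_j$ vanish at $0$ and have Lipschitz constant at most some $\zeta\lesssim b^\beta$. Let $G_j(p)$ be the $\mathbb R^u$ component of $F_j(p,\phi_j(p))$. It expands distances by at least $e^{\lambda/2}$, and $|G_j(0)|\le\zeta|\phi_j(0)|$. Its image thus covers $\{|p|\le b\}$. The transformed graph over this ball satisfies
$$\operatorname{Lip}\phi_{j+1}\le e^{-\lambda/2}(e^\tau\operatorname{Lip}\phi_j+2\zeta),\qquad|\phi_{j+1}(0)|\le e^{2\tau}|\phi_j(0)|.$$
The second inequality uses $|G_j^{-1}(0)|\le\zeta|\phi_j(0)|$. This proves (3.2) by induction.

Along an orbit $p_{j+1}=G_j(p_j)$ we also have
$$\det DG_j=(1+O(\zeta))\det A_j,\qquad|p_j|\le e^{-\lambda(g-j)/2}|p_g|+C\max_i|\phi_i(0)|.\tag{3.3}$$

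Let $D$ and $D'$ be the images under $\Psi_g$ of the two final graphs. Put $J(z)=|\det DT^g|_{E^u(z)}|$, and let $c_u$ be the volume of the unit ball in $\mathbb R^u$. Since $g\zeta\to0$, (3.2) and (3.3) give three facts.

(i) Every point of $W(y)$ or $W(y')$ at $d_{[0,g]}$-distance at most $2s^{1/2}$ from $z$ stays in the boxes up to time $g$. It is mapped into $D$ or $D'$ respectively, and the leafwise Jacobian of $T^g$ at that point is $(1+o(1))J(z)$.

(ii) In normal coordinates on $B(T^gz,3s)$, both $D$ and $D'$ are graphs over $E^u(T^gz)$ with slope $o(1)$ and height $o(s)$. Hence a ball of radius $s$ centred in $(D\cup D')\cap B(T^gz,s)$ meets each of them in volume $(1+o(1))c_us^u$.

(iii) Every point of $D'\cap B(T^gz,s)$ equals $T^gz'$ for some $z'\in W(y')$ with
$$d_{[0,g]}(z,z')\lesssim s,\qquad d(z,z')\lesssim e^{-\lambda g/2}s+s^{1+\beta}.$$
As $e^{-\lambda g/2}\le s$, we get $d(z,z')<w$, and so $z'\in W'$.

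**Step 3: transporting mass.** For $z\in W$ and $z'\in W'$, write $z\sim z'$ if
$$d_{[0,g]}(z,z')\le s^{1/2}\quad\text{and}\quad d(T^gz,T^gz')<s.$$
For $z\in W_0$, let $S(z)=\{z'\in W':z\sim z'\}$. By (i)–(iii), $T^gS(z)=D'\cap B(T^gz,s)$ and
$$|S(z)|=(1+o(1))\,c_us^u/J(z).$$

Now fix $z\in W_0$ and $z'\in S(z)$. Every $z_1\in W_0$ with $z_1\sim z'$ satisfies $d_{[0,g]}(z,z_1)\le2s^{1/2}$. By (i), $J(z_1)=(1+o(1))J(z)$. By (i) and (ii), the set of such $z_1$ has volume at most $(1+o(1))c_us^u/J(z)$. The kernel $k(z,z')=1_{z\sim z'}/|S(z)|$ therefore satisfies
$$\int_{W'}k(z,z')\,dz'=1,\qquad\int_{W_0}k(z,z')\,dz\le1+o(1).$$

If $z\sim z'$, then $|V(z)-V(z')|\le s^{1/4}$. Fubini's theorem gives
$$|W_0|\le(1+o(1))|W'|,\qquad\int_{W_0}V\le(1+o(1))\int_{W'}V+o(1)|W|.$$
Exchanging $y$ and $y'$ in the first inequality gives $(1-\theta)|W'|\le(1+o(1))|W|$. Since $|W\setminus W_0|\le(\theta+o(1))|W|$, we obtain
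$$PV(y)\le PV(y')+3\theta+o(1).$$
By symmetry, (3.1) follows. ∎

## 4. Independence of separated orbit segments

**Theorem 4.1.** *Assume (M), (H) or (E). For a.e. $\omega$ the following holds. Let $0<t_0<t_1<t_2$, and let $N\to\infty$ along any sequence. Let $U_N,V_N:M\to[0,1]$ have Lipschitz constants $e^{o(N)}$ for $d_{[0,t_0N]}$ and $d_{[t_1N,t_2N]}$ respectively. Under (E), and under (H) in the deterministic case, assume also that $\|U_N\circ f-U_N\|_1\to0$. Then*
$$\mathrm{Cov}_{\mu_\omega}(U_N,V_N)\to0.$$

*Proof.* We drop the index $N$ and put $\Delta=(t_1-t_0)/4$. All auxiliary parameters are taken from countable sets, so that a single null set of $\omega$ suffices.

Let $\Lambda$ be a block and $i\ge(t_0+\Delta)N$. By backward contraction, the oscillation of $U$ on an atom of $T^{-i}\xi$ that meets $T^{-i}\Lambda$ is at most $e^{-\lambda\Delta N+o(N)}$. Hence
$$\|U-E[U\mid T^{-i}\xi]\|_1\le\mu_{\sigma^i\omega}(\Lambda^c)+o(1).\tag{4.1}$$

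**Case (M).** Fix $0<\gamma<1/4$, $0<\varepsilon<\min(\lambda/2,c/3)$ and $0<\varepsilon'<\varepsilon\Delta/(8t_2)$. For a suitable block $\Lambda$ and constant $C_0$, there is a set $\Omega_*$ of positive measure on which $C(\cdot)\le C_0$, the fibre measure of $\Lambda^c$ is at most $\gamma$, and Lemma 3.1 holds for both $\varepsilon$ and $\varepsilon'$.

By Birkhoff's theorem, for large $N$ there are integers
$$i\in[(t_0+\Delta)N,(t_0+2\Delta)N],\qquad i'\in[(t_0+3\Delta)N,t_1N]$$
with $\sigma^i\omega,\sigma^{i'}\omega\in\Omega_*$. Put $g=i'-i\ge\Delta N$.

Apply Lemma 3.1 on the fibre $\sigma^{i'}\omega$ to $V\circ T^{-i'}$, with exponent $\varepsilon'$ and length $\lceil t_2N\rceil$. We get a function $h$ with $\operatorname{Lip}h\le e^{\varepsilon g/4}$. By (4.1) at time $i'$,
$$\mathrm{Cov}(U,V)=\mathrm{Cov}(U,h\circ T^{i'})+O(\gamma)+o(1).$$

Apply the lemma again, on the fibre $\sigma^i\omega$, to $V'=h\circ T^g$, with exponent $\varepsilon$ and length $g$. We get a conditional expectation $P$ and a function $h'$ with $\operatorname{Lip}h'\le e^{2\varepsilon g}$. On that fibre, exponential mixing gives
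$$\mathrm{Var}(PV')=\mathrm{Cov}(PV',V')\le\mathrm{Cov}(h',h\circ T^g)+\gamma\le4C_0e^{(3\varepsilon-c)g}+\gamma.$$
By (4.1) at time $i$ and the Cauchy–Schwarz inequality,
$$|\mathrm{Cov}(U,h\circ T^{i'})|\le\gamma+\sqrt\gamma+o(1).$$
Let $\gamma\to0$.

**Cases (H) and (E).** Let $I_N$ be the set of integers in $[(t_0+\Delta)N,(t_0+2\Delta)N]$. For $i\in I_N$, the analogue of (4.1) holds for $V$ and $T^{-i}\eta$. By Lemma 2.1,
$$\Big|E[UV]-\iint U(y)V(y')\,\kappa(T^iy,T^iy')\,d\mu_\omega(y)\,d\mu_\omega(y')\Big|\le2\mu_{\sigma^i\omega}(\Lambda^c)+o(1).\tag{4.2}$$

In the random case, average (4.2) over $i\in I_N$. The two-point motion is ergodic, so the averages of $\kappa(T^iy,T^iy')$ tend to $1$ a.e. They are nonnegative and have integral $1$ on each fibre. By Scheffé's lemma, they converge in $L^1(\mu_\omega\otimes\mu_\omega)$ for a.e. $\omega$. Thus $\limsup|\mathrm{Cov}(U,V)|\le2\mu(\Lambda^c)$, which is arbitrarily small.

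In the deterministic case, choose any $i\in I_N$ and put $\tilde U=U\circ T^{-i}-EU$. Every weak-$*$ limit of $\tilde U$ in $L^\infty$ is invariant and has mean zero, so it vanishes. Hence $\int\tilde U(y)\kappa(y,y')\,d\mu(y)\to0$ for a.e. $y'$. These integrals are bounded by $1$. Dominated convergence and (4.2) again give $\limsup|\mathrm{Cov}(U,V)|\le2\mu(\Lambda^c)$. ∎

## 5. Proof of Theorem D

Mollification extends (M) to Hölder observables, with a smaller $c$. In particular $ES_n^2/n\to\varsigma^2$. We first prove that
$$ES_n^4\le Cn^2.\tag{5.1}$$

Put $X_i=S_n\circ f^{in}$. The Hölder norm of $S_n^2$ is at most $Ce^{Kn}$ for some $K$. Choose an integer $A>2K/c$. For $|i-j|\ge A$, mixing gives
$$E[X_i^2X_j^2]\le(ES_n^2)^2+Ce^{(2K-cA)n}\le Cn^2.$$

Let $y_n=ES_n^4/n^2$, and expand $ES_{qn}^4=\sum E[X_iX_jX_kX_l]$ over $0\le i,j,k,l<q$. There are at most $q(2A)^3$ terms whose indices all have mutual distances less than $A$, and each of these is at most $n^2y_n$. Every other term contains a separated pair, say $i,j$, and is at most
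$$\|X_iX_j\|_2\|X_k\|_4\|X_l\|_4\le Cn^2\sqrt{y_n}.$$
Therefore
$$y_{qn}\le\frac{(2A)^3}{q}\,y_n+Cq^2\sqrt{y_n}.$$
With $q=4(2A)^3$ this gives $y_{qn}\le y_n/2+C'$, so $y_n$ is bounded along the powers of $q$. Expanding a general $n$ in base $q$ and using Minkowski's inequality proves (5.1).

By (5.1), stationarity and Kolmogorov's criterion, the interpolated processes are tight in $C[0,1]$. Any limit $Z$ is continuous and, by uniform integrability, satisfies $EZ(t)=0$ and $EZ(t)^2=\varsigma^2t$.

Replace $\varphi$ by a function within $1/n$ of it whose Lipschitz constant is polynomial in $n$. This does not change the limit. Take finitely many time intervals separated by gaps. Let $U$ be the complex exponential of an imaginary linear combination of the normalized increments over all but the last interval, and let $V$ be the corresponding function for the last interval. Theorem 4.1 applies to their real and imaginary parts, after an affine rescaling to $[0,1]$. By induction, the joint characteristic function of the increments of $Z$ factorizes.

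By continuity the gaps can be closed, so $Z$ has independent increments. A continuous process with independent increments is Gaussian, by Lévy's theorem [Ka]. Hence $Z$ is Brownian motion with variance $\varsigma^2$. ∎

## 6. General targets

From now on we write $a=a_n$.

### 6.1. Proof of Theorem A

By (T1) and Birkhoff's theorem, $\limsup E\mathcal N_n(J)\le|J|\int t^*dm$ for all bounded intervals $J$. So the sequence is tight, and every limit $\mathcal N$ satisfies the same bound. In particular $\mathcal N$ has no fixed atoms, and the counts in intervals converge jointly along the subsequence.

Put $\chi_n(\omega,y)=\min\{1,d(y,M\setminus H_{\omega,n})/w_n\}$. By (T2) and Lemma 2.2, the sum
$$\Sigma_n(J)=\sum_{ja\in J}\chi_n\circ T^j$$
differs from $\mathcal N_n(J)$ by $o(1)$ in $L^1(\mu_\omega)$.

Take intervals $J_1<\dots<J_q$ separated by gaps, and numbers $v_i\ge0$. Set
$$U=\exp\Big(-\sum_{i<q}v_i\Sigma_n(J_i)\Big),\qquad V=\exp\big(-v_q\Sigma_n(J_q)\big).$$
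Their Lipschitz constants in the orbit metrics are $O(a^{-1}w_n^{-1})=e^{o(1/a)}$. In the deterministic case, $\|U\circ f-U\|_1=O(a)$. Theorem 4.1 with $N=1/a$ and induction on $q$ show that the $\mathcal N(J_i)$ are independent.

The bound on $E\mathcal N(J)$ lets us close the gaps. A point process with independent increments and no fixed atoms is compound Poisson [Ka]. ∎

### 6.2. Identifying the limit

Let
$$R_n(k_1,k_2)=H_n\cap\bigcup_{k_1<k\le k_2}T^kH_n.$$
This is the part of the target that was also in the target between $k_1$ and $k_2$ steps earlier.

**Proposition 6.1.** *In the setting of Theorem A, suppose that for a.e. $\omega$*
$$\lim_{K\to\infty,\ \delta\to0}\ \limsup_n\ a^{-1}\mu_\omega(R_n(K,\delta/a))=0,\tag{6.1}$$
*and that, for all $K$ and $v>0$, the limit*
$$\psi_K(\omega,v)=\lim_n\frac{1-e^{-v}}a\int_{H_{\omega,n}}\exp\Big(-v\sum_{k=1}^K1_{H_n}\circ T^{-k}\Big)\,d\mu_\omega$$
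*exists. Put $\psi(v)=\int\lim_K\psi_K(\omega,v)\,dm$. Then for a.e. $\omega$, $\mathcal N_n$ converges to the compound Poisson process with $Ee^{-v\mathcal N(J)}=e^{-|J|\psi(v)}$.*

*Proof.* Write $I_j=1_{H_n}\circ T^j$. Telescoping gives
$$1-e^{-v\mathcal N_n(J)}=(1-e^{-v})\sum_{ja\in J}I_j\exp\Big(-v\sum_{ia\in J,\ i<j}I_i\Big).$$
Let $|J|\le\delta$, and replace the inner sum by $\sum_{k=1}^KI_{j-k}$. The first $K$ terms have total expectation $o(1)$, since $t^*(\sigma^j\omega)=o(j)$. Any other term changes only on $T^{-j}R_n(K,\delta/a)$.

Let $e_{K,\delta}(\omega)\le t^*(\omega)$ be the upper limit in (6.1). By Lemma 2.2 and Birkhoff's theorem, every limit point $\mathcal N$ satisfies, for rational $v$ and $\delta$,
$$\Big|E[1-e^{-v\mathcal N(J)}]-|J|\int\psi_K(\omega,v)\,dm\Big|\le|J|\int e_{K,\delta}\,dm.$$
The $\psi_K$ decrease in $K$. By dominated convergence, $E[1-e^{-v\mathcal N(J)}]=|J|(\psi(v)+o(1))$ uniformly as $|J|\to0$. Subdivide a given interval and use the independence of increments. ∎

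### 6.3. Long returns

Put $L=\lceil(\log a)^2\rceil$.

**Lemma 6.2.** *Suppose that, for some $q>0$, the fibrewise $a^q$-neighbourhood $H_n^+$ of $H_n$ satisfies $\mu_\omega(H_n^+)\le a\,t^+(\omega)$, with $t^+\in L^1(m)$. Under (M), for a.e. $\omega$,*
$$\limsup_n\ a^{-1}\mu_\omega(R_n(3L,\delta/a))=O_\omega(\delta).$$
*Under (H) or (E), the same holds if the targets are shrinking balls whose centres satisfy $(\omega,x_\omega)\in G_0$ almost surely. Here $G_0$ is a set of full measure independent of the targets.*

*Proof.* Assume (M). Choose $\varphi_n$ with $1_{H_n}\le\varphi_n\le1_{H_n^+}$ and Lipschitz constant $a^{-q}$. Choose $C_0$ with $m\{C\le C_0\}>0$. For large $k$ there is $k'\le k$ with $k-k'=o(k)$ and $C(\sigma^{-k'}\omega)\le C_0$. By Birkhoff's theorem, $\varphi_n\circ T^{-(k-k')}$ has Lipschitz constant at most $a^{-q}e^{o(k)}$ on the fibre $\sigma^{-k'}\omega$. Mixing from that fibre gives, for large $k$,
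$$\mu_\omega(H_n\cap T^kH_n)\le a^2t^+(\omega)t^+(\sigma^{-k}\omega)+a^{-2q}e^{-ck/2}.$$
Sum over $3L<k\le\delta/a$.

Now assume (H) or (E). Choose $C$ so that $\Gamma=\{z:\ell(z)\le C,\ \kappa(z,z)\le C\}$ has measure greater than $1/2$. The value $\kappa(z,z)$ is defined a.e., because the joint law in Lemma 2.1 is absolutely continuous. For $L<i\le2L$, define on the fibre $\sigma^{-i}\omega$
$$Y_i=\{z:T^i\eta(z)\subset H_n^+\},\qquad Z_i=\Big\{z:\xi(z)\subset\bigcup_{3L<k\le\delta/a}T^{k-i}H_n^+\Big\},$$
where inclusions are modulo conditional null sets.

For large $n$ we have $Ce^{-\lambda L}<a^q$. So if $y\in R_n(3L,\delta/a)$ and $T^{-i}y\in\Gamma$, then $T^{-i}y\in Y_i\cap Z_i$. The set $Y_i$ is $\eta$-measurable and $Z_i$ is $\xi$-measurable. Therefore
$$\mu_\omega\big(R_n(3L,\delta/a)\cap T^i\Gamma\big)\le C\mu_{\sigma^{-i}\omega}(Y_i)\,\mu_{\sigma^{-i}\omega}(Z_i)\le Ca^2t^+(\omega)\sum_{1\le k\le\delta/a}t^+(\sigma^{-k}\omega).\tag{6.2}$$

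Let $e_L$ be the indicator of the set of $y$ such that $T^{-i}y\in\Gamma$ for fewer than half of the $i\in(L,2L]$. By Birkhoff's theorem $e_L\to0$ a.e. Let $G_0$ be the set given by Lemma 2.3 for this sequence. The part of $H_{\omega,n}$ where $e_L=1$ then has measure $o(a)$. Averaging over $i$ shows that the rest of $R_n(3L,\delta/a)$ has measure at most twice the right side of (6.2). ∎

## 7. Proof of Theorem B

In all three cases $\mu$ has positive entropy. For SRB measures this follows from the entropy formula [LS].

### 7.1. Sizes of balls and short returns

For a fixed centre, $r\mapsto\mu(B(x,r))$ has a finite derivative at almost every $r$. Using small balls with such radii, we obtain a finite partition $\mathcal P$ with $h_\mu(f,\mathcal P)>0$ such that the $\delta$-neighbourhood of its boundary has measure $O(\delta)$.

By Borel–Cantelli, for a.e. $y$ the distance from $f^{-j}y$ to $\partial\mathcal P$ is at least $c(y)(j+1)^{-2}$ for all $j\ge0$. Since $f^{-1}$ is Lipschitz, there is $K$ such that, for large $n$, the ball $B(y,e^{-Kn})$ lies in one atom of $\bigvee_{0\le j<n}f^j\mathcal P$.

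Apply the Shannon–McMillan–Breiman theorem and the Ornstein–Weiss theorem [OW] to $f^{-1}$. They say that the reciprocal measure of this atom, and the first return time of $y$ to it, both equal $e^{n(h_\mu(f,\mathcal P)+o(1))}$. So there is $c_1>0$ such that, for a.e. $y$ and small $r$,
$$r^{d+1}\le\mu(B(y,r))\le r^{c_1},\qquad d(f^{-k}y,y)>2r\quad\text{for }1\le k\le r^{-c_1}.\tag{7.1}$$
The lower bound $r^{d+1}$ holds a.e. for every finite measure on $M$.

Apply Lemma 2.3 to the indicators of the sets where the last property in (7.1) fails for some $r\le1/k$. Let $H_n=B(x,r_n)$ with $r_n\to0$, and $a=\mu(H_n)$. Since $L=O(\log^2r_n)$, we get, for a.e. $x$ and every such sequence,
$$\mu(R_n(0,3L))=o(a).\tag{7.2}$$

### 7.2. Thin annuli

Put $A(x,r)=\{y:|d(x,y)-r|\le r^2\}$.

**Lemma 7.1.** *If $\mu$ is SRB, or if $d=2$ and $\mu$ has positive entropy, then for a.e. $x$,*
$$\mu(A(x,r))=o(\mu(B(x,r)))\qquad(r\to0).$$

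*Proof.* If $x$ is a density point of a set $\Lambda$, then
$$\mu(A(x,r)\setminus\Lambda)=o\big(\mu(B(x,r))+\mu(A(x,r))\big).$$
So it suffices to estimate $\mu(A(x,r)\cap\Lambda)$ for a.e. $x\in\Lambda$, for sets $\Lambda$ of measure arbitrarily close to $1$.

**SRB measures.** Let $\Lambda$ be a block, and suppose that an atom of $\xi$ meets $A(x,r)\cap\Lambda$ at $z$. Use normal coordinates at $x$. By (P2), inside $B(x,3r)$ the atom is a graph of bounded slope and height $O(r^{1+\beta})$ over an affine $u$-plane.

A spherical shell of radius $r$ and thickness $O(r^{1+\beta})$ meets any affine $u$-plane in volume $O(r^{u+\beta/2})$. On the other hand, $\mu^\xi_z(B(x,3r))\ge r^u/C$. Integrating over atoms gives
$$\mu(A(x,r)\cap\Lambda)\le Cr^{\beta/2}\mu(B(x,3r)).$$

A cover by balls of radius $s/2$ whose fixed dilates have bounded overlap shows that
$$\int\frac{\mu(B(x,6s))}{\mu(B(x,s))}\,d\mu(x)\le C.$$
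Markov's inequality and Borel–Cantelli along $s=2^{-n}$ give $\mu(B(x,3r))\le C(\log r)^2\mu(B(x,r))$ for a.e. $x$ and small $r$. This proves the claim.

**Surfaces.** The measure is hyperbolic by Ruelle's inequality. It is therefore exact dimensional [BPS], and its dimension $D$ is positive by (7.1). Put $\varepsilon=D/100$. Let $\Lambda$ be a compact set on which
$$s^{D+\varepsilon}\le\mu(B(y,s))\le s^{D-\varepsilon}$$
holds uniformly for small $s$.

For $s=2^{-n}$, call $x\in\Lambda$ *bad* if $\mu(A(x,r)\cap\Lambda)\ge s^{D+2\varepsilon}$ for some $r\in[s/2,s]$. It suffices to show that a.e. $x\in\Lambda$ is bad for only finitely many $n$.

Consider the quadruples $(x,y_1,y_2,y_3)\in\Lambda^4$ such that the $y_i$ have mutual distances at least $s^{6/5}$ and lie in a common annulus $A(x,r)$ with $r\in[s/2,s]$. Balls of radius $s^{6/5}$ centred in $\Lambda$ have measure $o(s^{D+2\varepsilon})$. So for each bad $x$, the admissible triples have measure at least $s^{3D+6\varepsilon}/8$.

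Conversely, fix an admissible triple and use normal coordinates at $y_1$. The $y_i$ lie within $O(s^2)$ of a Euclidean circle of radius at most $s$. The area of an inscribed triangle is the product of its sides divided by four times the radius. Moving the vertices by $O(s^2)$ changes the area by $O(s^3)$. Hence the triangle $y_1y_2y_3$ has area at least $s^{13/5}/C$.

If $x$ and $x'$ both complete this triple, subtracting the equations for the squared distances gives
$$\langle x-x',y_i-y_1\rangle=O(s^3),\qquad i=2,3.$$
By Cramer's rule, $|x-x'|=O(s^{4-13/5})$, which is less than $s^{6/5}$. So the possible $x$ have measure at most $s^{6(D-\varepsilon)/5}$.

Also $y_2,y_3\in B(y_1,3s)$, so the triples have total measure $O(s^{2(D-\varepsilon)})$. By Fubini's theorem,
$$\mu\{x\text{ bad}\}\le Cs^{\frac{16}5(D-\varepsilon)-3D-6\varepsilon}\le Cs^{D/10}.$$
Borel–Cantelli completes the proof. ∎

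### 7.3. Conclusion

Fix a typical $x$ and any sequence $r_n\to0$. Let $H_n=B(x,r_n)$ and $a_n=\mu(H_n)$. By (7.1) and Lemma 7.1, (T2) holds with $w_n=r_n^2$, and Lemma 6.2 applies with $q=2/c_1$. Together with (7.2), this gives (6.1) and $\psi_K(v)=1-e^{-v}$. Proposition 6.1 proves Theorem B. ∎

## 8. Proof of Theorem C

Condition (T2) holds with $w_n=a^2$. The neighbourhood condition in Lemma 6.2 holds with $q=1$ and $t^+=C(1+t^*)$. Let $G$ be the set given by Lemma 2.3 for $e_k=1_{\{\ell>k\}}$. Under (H), intersect it with $G_0$.

**Returns at times $K<k\le3L$.** Fix a typical $\omega$ and $\gamma>0$. Let $r$ be the radius of $H_{\omega,n}$, so that $r\asymp a^{1/d}$. Since $(\omega,x_\omega)\in G$, there is a block $\Lambda=\{\ell\le\ell_*\}$ with $\mathrm{vol}(H_{\omega,n}\setminus\Lambda)\le\gamma a$ for large $n$.

Put $R=\min(e^{\lambda k}r,1/\ell_*)$. Let $B'$ be the $\ell_*r$-neighbourhood of $H_{\sigma^{-k}\omega,n}$. Suppose that an atom of $\xi$ meets $H_n\cap\Lambda\cap T^kH_n$ at $z$. By (P1), $\xi(z)\cap B(z,R)\subset T^kB'$. By (P2),
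$$\mu_z^\xi(H_n)\le C(r/R)^u\mu^\xi_z(B(z,R))\le C(r/R)\,\mu^\xi_z(T^kB').$$
Integrating over atoms and using the invariance of volume,
$$\mu_\omega(H_n\cap\Lambda\cap T^kH_n)\le C(e^{-\lambda k}+r)\big(t^*(\sigma^{-k}\omega)+t^*(\omega)\big)\,a.\tag{8.1}$$
Now $t^*(\sigma^{-k}\omega)=o(k)$ and $rL^2\to0$. Hence
$$\limsup_n\ a^{-1}\mu_\omega(R_n(K,3L))\le\gamma+C_{\omega,\gamma}\sum_{k>K}ke^{-\lambda k}.$$
Let $K\to\infty$ and then $\gamma\to0$. With Lemma 6.2, this proves (6.1).

**Cluster limits.** Write $y=\exp_{x_\omega}(a^{1/d}p)$, and fix $k$. If $f_\omega^{-k}x_\omega\ne x_{\sigma^{-k}\omega}$, then $H_n\cap T^kH_n$ misses the fibre over $\omega$ for large $n$. Otherwise $1_{H_n}(T^{-k}y)$ converges, for a.e. $p$, to the indicator of $\{Df_\omega^{-k}p\in D_{\sigma^{-k}\omega}\}$. So the limits $\psi_K$ exist, and
$$\psi(v)=(1-e^{-v})\sum_{j\ge0}\alpha_je^{-vj}=\sum_{j\ge1}(\alpha_{j-1}-\alpha_j)(1-e^{-vj}).$$

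The coefficients are nonnegative. Indeed, send $(\omega,p)$ to $(\sigma^{-k}\omega,Df_\omega^{-k}p)$, where $k$ is the first time counted by $\nu$. This map is injective and measure preserving, and it takes $\{\nu=j\}$ into $\{\nu=j-1\}$. Proposition 6.1 now proves the first assertion.

**Every centre.** Under (M), the set $G$ was used only to choose $\Lambda$ in (8.1). Suppose that $f$ has a strong unstable bundle $E^{uu}$, and let $x$ be any point. Take a strong unstable foliation box about $x$. Its plaques are uniformly contracted by $f^{-1}$. By the absolute continuity of this foliation, the conditional measures of volume on the plaques have densities bounded above and below. Using these plaques in place of $\xi$, and $\dim E^{uu}$ in place of $u$, gives (8.1) with $\Lambda=M$. Thus we can take $G=M$. ∎

## References

[AFGV] J. Atnip, G. Froyland, C. González-Tokman, S. Vaienti, *Compound Poisson statistics for dynamical systems via spectral perturbation*, Nonlinearity 38 (2025); arXiv:2308.10798.

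[AHV] L. Amorim, N. Haydn, S. Vaienti, *Compound Poisson distributions for random dynamical systems using probabilistic approximations*, arXiv:2402.02759.

[Au] M. Auer, *Quenched limit theorems via mixing of all orders for random dynamical systems*, arXiv:2605.30964.

[BG] M. Björklund, A. Gorodnik, *Central limit theorems for group actions which are exponentially mixing of all orders*, J. Anal. Math. 141 (2020).

[BL] J. Bahnmüller, P.-D. Liu, *Characterization of measures satisfying the Pesin entropy formula for random dynamical systems*, J. Dynam. Differential Equations 10 (1998).

[BO] S. Ben Ovadia, *Symbolic dynamics for non-uniformly hyperbolic diffeomorphisms of compact smooth manifolds*, J. Mod. Dyn. 13 (2018).

[BP] L. Barreira, Ya. Pesin, *Nonuniform Hyperbolicity*, Cambridge University Press, 2007.

[BPS] L. Barreira, Ya. Pesin, J. Schmeling, *Dimension and product structure of hyperbolic measures*, Ann. of Math. 149 (1999).

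[BT] H. Bruin, M. Todd, *Return time statistics of invariant measures for interval maps with positive Lyapunov exponent*, Stoch. Dyn. 9 (2009).

[BuSu] L. Bunimovich, Y. Su, *Back to boundaries in billiards*, arXiv:2203.00785.

[BzS] J. Buzzi, O. Sarig, *Uniqueness of equilibrium measures for countable Markov shifts and multidimensional piecewise expanding maps*, Ergodic Theory Dynam. Systems 23 (2003).

[CC] J.-R. Chazottes, P. Collet, *Poisson approximation for the number of visits to balls in nonuniformly hyperbolic dynamical systems*, arXiv:1007.0171.

[DFL] D. Dolgopyat, B. Fayad, S. Liu, *Multiple Borel Cantelli Lemma in dynamics and MultiLog law for recurrence*, arXiv:2103.08382.

[DKR] D. Dolgopyat, A. Kanigowski, F. Rodriguez Hertz, *Exponential mixing implies Bernoulli*, arXiv:2106.03147.

[Do] D. Dolgopyat, *Limit theorems for partially hyperbolic systems*, Trans. Amer. Math. Soc. 356 (2004).

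[HHL] T. Hsing, J. Hüsler, M. R. Leadbetter, *On the exceedance point process for a stationary sequence*, Probab. Theory Related Fields 78 (1988).

[HW] N. Haydn, K. Wasilewska, *Limiting distribution and error terms for the number of visits to balls in non-uniformly hyperbolic dynamical systems*, arXiv:1402.2990.

[Ka] O. Kallenberg, *Foundations of Modern Probability*, 2nd ed., Springer, 2002, Chapters 12, 13 and 16.

[KL] Yu. Kifer, P.-D. Liu, *Random dynamics*, in Handbook of Dynamical Systems 1B, Elsevier, 2006.

[Le] F. Ledrappier, *Propriétés ergodiques des mesures de Sinaï*, Publ. Math. IHÉS 59 (1984).

[LQ] P.-D. Liu, M. Qian, *Smooth Ergodic Theory of Random Dynamical Systems*, Lecture Notes in Math. 1606, Springer, 1995.

[LS] F. Ledrappier, J.-M. Strelcyn, *A proof of the estimation from below in Pesin's entropy formula*, Ergodic Theory Dynam. Systems 2 (1982).

[Ma] A. Maldonado, *Exponentially mixing SRB measures are Bernoulli*, arXiv:2504.04044.

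[OW] D. Ornstein, B. Weiss, *Entropy and data compression schemes*, IEEE Trans. Inform. Theory 39 (1993).

[PS] F. Pène, B. Saussol, *Poisson law for some nonuniformly hyperbolic dynamical systems with polynomial rate of mixing*, arXiv:1401.3599.

[PUZ] Ł. Pawelec, M. Urbański, A. Zdunik, *Thin annuli property and exponential distribution of return times for Weakly Markov systems*, arXiv:1605.06917.

[Sa1] O. Sarig, *Symbolic dynamics for surface diffeomorphisms with positive entropy*, J. Amer. Math. Soc. 26 (2013).

[Sa2] O. Sarig, *Bernoulli equilibrium states for surface diffeomorphisms*, J. Mod. Dyn. 5 (2011).

[Zw] R. Zweimüller, *Hitting times and positions in rare events*, arXiv:1810.10381.
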